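\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\me}{\mathrm e}
\newcommand{\V}[1]{\boldsymbol{#1}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\sh}{\operatorname{sh}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Large Deviation Principles for the Rank of Random Matrices\\ and Block Model Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hunter, Kwan, Sauermann and Sawhney~\cite{HKSS} proved that a uniformly random $n\times n$ sign matrix has nullity at least $k$ with probability at most $\me^{-ckn}$. We find the exact exponent whenever $k\gg n/\log n$: the probability is $2^{-(1+o(1))kn}$ (and we allow any finitely supported integer entries). We also establish a large deviation principle at speed $n^2$ for the nullity of block model random graphs and of graphs sampled from a step graphon. For the binomial random graph, the rate function has a corner at nullity~$n/5$.
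\end{abstract}

\section{Introduction}

How unlikely is it that a large random matrix loses a positive proportion of its rank? The natural language for such questions is that of large deviations, which we need only in the following special case.

\begin{definition}\label{df:LDP}
Let $I:[0,1]\to[0,\infty)$ be continuous. Random variables $Z_n\in[0,1]$ obey a \emph{large deviation principle} (\emph{LDP}) with \emph{speed} $n^2$ and \emph{rate function} $I$ if
\begin{itemize}[nosep]
\item $\liminf_{n\to\infty} n^{-2}\log\P(Z_n\in O)\ge-\inf_O I$ for all open $O\subseteq[0,1]$,
\item $\limsup_{n\to\infty} n^{-2}\log\P(Z_n\in F)\le-\inf_F I$ for all closed $F\subseteq[0,1]$.
\end{itemize}
\end{definition}

The \emph{nullity} $\nul(M)$ of a square matrix is the dimension of its real kernel. For a probability measure $\mu$ on $\Z$, let $M_n(\mu)$ be the $n\times n$ matrix with independent entries of law~$\mu$. If $\rho$ is the largest atom of $\mu$, then $k+1$ given rows are all constant at the most likely value with probability $\rho^{(k+1)n}$, and this forces the nullity to be at least~$k$. The natural prediction is that, on the exponential scale, nothing is cheaper than such degenerate rows.

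For $k=1$ this is the singularity problem. After the work of Koml\'os~\cite{Komlos}, Kahn, Koml\'os and Szemer\'edi~\cite{KKS}, Tao and Vu~\cite{TaoVu} and Bourgain, Vu and Wood~\cite{BVW}, it was solved for random signs by Tikhomirov~\cite{Tikhomirov}. The exponent is also known for bounded~$k$.

\begin{theorem}[Jain, Sah and Sawhney~\cite{JSS}]
If $\mu$ is uniform on $\{0,1\}$ and $k\ge1$ is fixed, then $\P(\nul M_n(\mu)\ge k)=2^{-(1+o(1))kn}$.
\end{theorem}

For growing $k$, Rudelson~\cite{Rudelson} obtained a bound of the predicted order when $k=O(\sqrt n)$. This restriction was later removed.

\begin{theorem}[Hunter, Kwan, Sauermann and Sawhney~\cite{HKSS}]\label{th:HKSS}
There is $c>0$ such that, for $\mu$ uniform on $\{-1,1\}$ and all $1\le k\le n$, we have $\P(\nul M_n(\mu)\ge k)\le\me^{-ckn}$.
\end{theorem}

When $k=\kappa n$, exposing the rows one by one also gives the upper bound $2^{n-k^2}$. This is essentially the truth for uniform $0/1$ matrices over $\F_2$, but the prediction over $\R$ is $2^{-\kappa n^2}$ rather than $2^{-\kappa^2n^2}$. We are not aware of any $\kappa\in(0,1)$ for which the exponent was known, or was known to exist. Our first result confirms the prediction in this regime and somewhat below it.

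\begin{theorem}\label{th:iid}
Let $\mu$ be a finitely supported probability measure on $\Z$ with largest atom $\rho<1$. If $k=k(n)<n$ satisfies $k\log n/n\to\infty$, then
$$
\P(\nul M_n(\mu)\ge k)=\rho^{(1+o(1))kn}.
$$
In particular, $\nul(M_n(\mu))/n$ obeys an LDP with speed $n^2$ and rate function $\kappa\mapsto\kappa\log(1/\rho)$.
\end{theorem}

Our method does not reach $k=O(n/\log n)$, and we make no claim there.

Next we turn to graphs, where the \emph{nullity} $\nul(G)$ is that of the adjacency matrix. Symmetric random matrices are harder to handle. Costello, Tao and Vu~\cite{CTV} showed that they are almost always non-singular, Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} obtained an exponential bound, and Han~\cite{Han} proved an analogue of Rudelson's inequality. None of these results identifies an exponent.

Fix $\ell\ge1$ and a symmetric matrix $\V p\in(0,1)^{\ell\times\ell}$. For a non-negative integer vector $\V a=(a_1,\dots,a_\ell)$, the \emph{block model} $\G(\V a,\V p)$ has $a_i$ vertices in its $i$-th block, and two vertices from blocks $i$ and $j$ are joined with probability $p_{i,j}$, independently for all pairs. Put
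$$
b_{i,j}:=-\log\max\{p_{i,j},1-p_{i,j}\}>0,\qquad
\Phi(\V c,\V d):=\frac12\sum_{i,j\in[\ell]}b_{i,j}\,(d_id_j+2d_ic_j).
$$
For a probability vector $\V\alpha\in[0,1]^\ell$ and $\kappa\in[0,1]$, define
\begin{equation}\label{eq:J}
J_{\V\alpha,\V p}(\kappa):=\min\left\{\Phi(\V c,\V d)\ :\ \V h,\V c,\V d\in[0,1]^\ell,\ \ \V h+\V c+\V d=\V\alpha,\ \ \|\V d\|_1-\|\V h\|_1\ge\kappa\right\}.
\end{equation}
Informally, we colour the vertices with three colours $H,C,D$, whose densities in the blocks are $\V h,\V c,\V d$. Then $\Phi$ is the price of giving every pair between $D$ and $C\cup D$ its most likely status.

\begin{theorem}\label{th:block}
Let $\V a_n$ be non-negative integer vectors with $\|\V a_n\|_1=n$ and $\V a_n/n\to\V\alpha$. Then $\nul(\G(\V a_n,\V p))/n$ obeys an LDP with speed $n^2$ and rate function $J_{\V\alpha,\V p}$.
\end{theorem}

Already for one block, degenerate rows are not always the cheapest explanation.

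\begin{corollary}\label{cr:Gnp}
For fixed $p\in(0,1)$, the variables $\nul(\G(n,p))/n$ obey an LDP with speed $n^2$ and rate function
$$
\kappa\mapsto\min\left\{\kappa-\frac{\kappa^2}2,\ \frac{(1+\kappa)^2}8\right\}\cdot\log\frac1{\max\{p,1-p\}}.
$$
\end{corollary}

The two expressions cross at $\kappa=1/5$. Taking $p=1/2$, we see that the number of graphs on $[n]$ of rank at most $r=\Theta(n)$ is $2^{\max\{r^2/2,\;rn/2-r^2/8\}+o(n^2)}$. The exponent is the Erd\H os--Gallai bound~\cite{EG} for the number of edges in a graph with matching number at most~$r/2$.

Now let $W$ be a \emph{step graphon} with $\ell$ parts of positive measure and value matrix~$\V p$. In the sampled graph $\G(n,W)$, each of the $n$ vertices independently picks a part, with probabilities equal to the measures of the parts, and the edges are then drawn as in the block model.

\begin{theorem}\label{th:step}
For $W$ as above, $\nul(\G(n,W))/n$ obeys an LDP with speed $n^2$ and rate function $R_{\V p}:=\min_{\V\alpha}J_{\V\alpha,\V p}$, the minimum being over all probability vectors $\V\alpha\in[0,1]^\ell$.
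\end{theorem}

For these three graph models, LDPs in the cut metric are due to Chatterjee and Varadhan~\cite{CV}, Borgs, Chayes, Gaudio, Petti and Sen~\cite{BCGPS}, and Greb\'\i k and Pikhurko~\cite{GP}. They do not apply to the rank, which is not continuous in that metric: a perfect matching has full rank and is close to the empty graph. What we take from~\cite{GP} is the passage from block models to step graphons by conditioning on the block sizes. Our proof for block models resembles theirs in that one attaches a hidden colouring to the graph, notes that any data with $\me^{o(n^2)}$ possible values are free at speed $n^2$, and obtains the rate by minimising over these data. Here the hidden data include a bounded number of linear subspaces, chosen from a small net of subspaces (Lemma~\ref{lm:Net}). The outcome is the following deterministic statement.

\begin{theorem}\label{th:Colour}
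For every $\e>0$ and all sufficiently large $n$, the graphs on $[n]$ can be split into at most $\me^{\e n^2}$ classes, each equipped with a partition $[n]=H\cup C\cup D$, so that
\begin{enumerate}[(i),nosep]
\item every graph $G$ in the class satisfies $\nul(G)\le|D|-|H|+\e n$;
\item a graph in the class is determined by its restriction to the pairs that meet $H$ or lie inside~$C$.
\end{enumerate}
\end{theorem}

Our exponents have earlier counterparts in other settings. They match the dimensions of \emph{linear} spaces of matrices of bounded rank, found by Flanders~\cite{Flanders} and Meshulam~\cite{Meshulam}. The exponent in Theorem~\ref{th:iid} also matches Katznelson's count~\cite{Katznelson} of integer matrices of fixed size and rank with large entries. The sources of our other tools are named where the tools are used.

Section~\ref{se:Prelim} collects standard facts. Section~\ref{se:Cont} proves a container lemma for bilinear forms, which Section~\ref{se:Short} uses to build the net. Theorems~\ref{th:iid} and~\ref{th:Colour} are proved in Sections~\ref{se:iid} and~\ref{se:Colour} respectively, and Section~\ref{se:LDP} derives the LDPs for graphs.

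\section{Preliminaries}\label{se:Prelim}

All logarithms are natural. We will verify Definition~\ref{df:LDP} through tail probabilities.

\begin{lemma}\label{lm:Tail}
Let $I:[0,1]\to[0,\infty)$ be continuous and strictly increasing, with $I(0)=0$. If $n^{-2}\log\P(Z_n\ge\kappa)\to-I(\kappa)$ for all $\kappa\in(0,1)$, then the variables $Z_n\in[0,1]$ obey an LDP with speed $n^2$ and rate function~$I$.
\end{lemma}
\begin{proof}
A closed set $F$ lies in $[\kappa,1]$ for every $\kappa\le\min F$, which gives the upper bound. An open set contains, arbitrarily near each of its points, an interval $[\kappa_1,\kappa_2)$ with $0<\kappa_1<\kappa_2<1$. Since $I(\kappa_2)>I(\kappa_1)$, this interval has probability $(1-o(1))\,\P(Z_n\ge\kappa_1)$.
\end{proof}

\subsection{Linear algebra}

Over any field, the points of a $d$-dimensional affine subspace of $\F^n$ are determined by some $d$ of their coordinates. Hence the subspace has at most $|\Sigma|^d$ points in $\Sigma^n$ for every finite $\Sigma\subseteq\F$. Also, its measure under $\mu^{\otimes n}$ is at most $\rho^{n-d}$, where $\rho$ is the largest atom of~$\mu$. We call these \emph{Odlyzko's bounds}~\cite{Odlyzko}.

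We use the metric $\Delta(U,U'):=\dim(U+U')-\dim(U\cap U')$ on the subspaces of~$\R^n$. It is preserved by taking orthogonal complements $U\mapsto U^\perp$, which always refer to the standard inner product. For a real symmetric matrix $B$, let $\nul(B|U)$ be the nullity of the bilinear form $z^TBz'$ restricted to~$U$. The column space of $B$ carries the well-defined form $\langle Bz,Bz'\rangle_B:=z^TBz'$. A subspace of the column space is \emph{isotropic} if this form vanishes identically on it.

\begin{lemma}\label{lm:Iso}
If $U_0$ is isotropic and $U$ is any subspace, then
$$
\nul(B|U^\perp)\ge\nul(B)+\dim U-2\Delta(U,U_0).
$$
\end{lemma}
\begin{proof}
The space $\{z:Bz\in U_0\}$ has dimension $\nul(B)+\dim U_0$. It lies in $U_0^\perp$ by isotropy, and each of its elements satisfies $y^TBz=0$ for all $y\in U_0^\perp$. Thus $\nul(B|U_0^\perp)\ge\nul(B)+\dim U_0$. Restricting a form to a hyperplane changes its nullity by at most~$1$. So replacing $U_0$ by $U$ changes each side by at most $\Delta(U,U_0)$.
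\end{proof}

\subsection{Lattices}

A subspace $U\subseteq\R^n$ is \emph{rational} if it is spanned by integer vectors. We then write $\det U$ for the covolume of the lattice $U\cap\Z^n$ in $U$, with $\det\{0\}=1$. The square of $\det U$ is a positive integer, and (see e.g.\ \cite[Chapter~I]{Schmidt})
\begin{equation}\label{eq:det}
\det U^\perp=\det U,\qquad \det(U+U')\det(U\cap U')\le\det U\,\det U'.
\end{equation}
Vaaler~\cite{Vaaler} proved that every $d$-dimensional central section of the unit cube has volume at least~$1$. So, if $\dim U=d$, some translate of $U\cap[-T/2,T/2]^n$ inside $U$ contains at least $T^d/\det U$ integer points. Taking differences, we get
\begin{equation}\label{eq:Vaaler}
\left|\,U\cap\Z^n\cap[-T,T]^n\right|\ge T^d/\det U.
\end{equation}
We also need the reverse Minkowski theorem.

\begin{theorem}[Regev and Stephens-Davidowitz~\cite{RSD}]\label{th:RSD}
There is an absolute constant $C_0$ with the following property. If $n\ge2$ and every sublattice of a lattice $\Lambda\subseteq\R^n$ has covolume at least $1$ in its span, then $\sum_{y\in\Lambda}\exp(-C_0(\log n)^2\|y\|_2^2)\le3/2$.
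\end{theorem}

\section{Containers for bilinear forms}\label{se:Cont}

Throughout this section $\delta,\rho_0\in(0,1)$ are fixed and $n$ is sufficiently large in terms of them. Let $q$ be a prime with $n^{1/10}\le q\le2n^{1/10}$, and let $r$ be an integer with $\delta n\le r\le n$. Let $\mu$ be a probability measure on $\F_q$ whose largest atom $\rho$ is at most~$\rho_0$. We write $\mu$ also for its product powers, and $\mu_X$ for $\mu$ conditioned on a set $X\subseteq\F_q^r$. Put
$$
m:=q^4,\qquad\gamma:=\frac{\log q}{\log(1/\rho)}.
$$

The first lemma says that sums of many samples from a large set are well spread. Inequalities of this kind for cubes in $\Z^r$ are proved by a similar induction in~\cite{DGIM}.

\begin{lemma}\label{lm:Flat}
If $\mu(X)>0$, then every atom of the $m$-fold convolution of $\mu_X$ is at most $(3/q)^r\mu(X)^{-\gamma}$.
\end{lemma}
\begin{proof}
Since $\gamma=O(\log q)$, we can define $\theta>1$ by $m(1-1/\theta)=\gamma$. For $f:\F_q^j\to[0,\infty)$, let $f\mu$ be the measure with density $f$, and let $\|f\|$ be the norm of $f$ in $L^\theta(\mu)$. We prove by induction on $j$ that
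\begin{equation}\label{eq:Conv}
\max_z\,(f_1\mu*\dots*f_m\mu)(z)\le(3/q)^j\prod_{i=1}^m\|f_i\|.
\end{equation}
The lemma is the case $j=r$ and $f_i=\mathbf 1_X/\mu(X)$.

Let $j=1$. By Fourier inversion and H\"older's inequality, it suffices to show that
\begin{equation}\label{eq:One}
\frac1q\sum_{\xi\in\F_q}|\widehat\nu(\xi)|^m\le\frac3q\,\|f\|^m
\end{equation}
whenever $\nu=f\mu$ is a probability measure. Let $K:=\E_\nu\log f\ge0$ be its relative entropy. By Jensen's inequality, $\|f\|^\theta=\E_\nu f^{\theta-1}\ge\me^{(\theta-1)K}$, so $\|f\|^m\ge\me^{\gamma K}\ge1$.

Suppose that all atoms of $\nu$ are at most $1-1/q$. Then two independent samples differ with probability at least $1/q$, and for $\xi\ne0$ we have
$$
|\widehat\nu(\xi)|^2\le1-\frac{1-\cos(2\pi/q)}q\le1-\frac8{q^3}.
$$
Hence $|\widehat\nu(\xi)|^m\le\me^{-4q}\le1/q$, and the left-hand side of~\eqref{eq:One} is at most $2/q$. In the remaining case, the Shannon entropy of $\nu$ is at most $3(\log q)/q$, so $K\ge\log(1/\rho)-3(\log q)/q$. Then $\me^{\gamma K}\ge(1-o(1))q$, and the right-hand side of~\eqref{eq:One} exceeds~$1$. So~\eqref{eq:One} holds in both cases.

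For $j>1$, fix the last coordinates $a_1,\dots,a_m$ of the $m$ summands and apply the induction hypothesis to the functions $f_i(\cdot,a_i)$. This bounds the convolution at $z$ by $(3/q)^{j-1}(g_1\mu*\dots*g_m\mu)(z_j)$, where $g_i(a):=\|f_i(\cdot,a)\|$. As $\|g_i\|=\|f_i\|$, the case $j=1$ completes the proof.
\end{proof}

For the standard inner product on $\{-1,1\}^r$, an anti-concentration result like the next one is due to Rao and Yehudayoff~\cite{RY}. A related extremal theorem was proved by Kupavskii and Weltge~\cite{KW}. We need an arbitrary invertible form, and for this we use Bourgain's device~\cite{Bourgain} of replacing the two variables by sums of independent copies.

\begin{lemma}\label{lm:Anti}
Let $M\in\F_q^{r\times r}$ be invertible and let $X,Y\subseteq\F_q^r$ satisfy $\mu(X)\mu(Y)\ge\rho^{(1-\delta)r}$. If $x\sim\mu_X$ and $y\sim\mu_Y$ are independent, then $\P(x^TMy=c)\le2/q$ for every $c\in\F_q$.
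\end{lemma}
\begin{proof}
It is enough to show that $\beta:=|\E\,\chi(x^TMy)|\le1/q$ for each non-trivial additive character~$\chi$. Let $u:=\sum_{i=1}^m(x_i-x_i')$ and $v:=\sum_{i=1}^m(y_i-y_i')$, where all summands are independent copies of $x$ and $y$ respectively. Two applications of H\"older's inequality give
$$
\beta^{2m}\le\E_x|\E_y\,\chi(x^TMy)|^{2m}=\E_{x,v}\,\chi(x^TMv),\qquad
\beta^{4m^2}\le\E_v|\E_x\,\chi(x^TMv)|^{2m}=\E_{u,v}\,\chi(u^TMv).
$$
Since $M$ is invertible, the matrix $(\chi(u^TMv))_{u,v\in\F_q^r}$ is $q^{r/2}$ times a unitary matrix. The squared $\ell^2$-norm of a probability vector is at most its largest entry, and Lemma~\ref{lm:Flat} bounds the atoms of $u$ and~$v$. Hence
$$
\beta^{4m^2}\le\left(q^r\,(3/q)^{2r}\,(\mu(X)\mu(Y))^{-\gamma}\right)^{1/2}\le(9q^{-\delta})^{r/2}\le\me^{-r}.
$$
Thus $\beta\le\exp(-r/(4q^8))$, which is at most $1/q$ because $r\ge\delta(q/2)^{10}$.
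\end{proof}

We now run the algorithm of Kleitman and Winston~\cite{KlW}. Call a pair of sets $P,Q\subseteq\F_q^r$ an \emph{$(M,S)$-biclique} if $x^TMy\in S$ for all $x\in P$ and $y\in Q$.

\begin{lemma}\label{lm:Cont}
Let $M$ be invertible, let $S\subseteq\F_q$ satisfy $2|S|\le q^{1/3}$, and put $t:=\lceil3r/\gamma\rceil$. To each sequence $\sigma$ of at most $t$ terms from $\F_q^r\cup\{*\}$ one can assign sets $X_\sigma,Y_\sigma\subseteq\F_q^r$ with
$$
\mu(X_\sigma)\mu(Y_\sigma)\le\rho^{(1-\delta)r}
$$
so that every $(M,S)$-biclique $(P,Q)$ satisfies $P\subseteq X_\sigma$ and $Q\subseteq Y_\sigma$ for some $\sigma$ with terms in $P\cup\{*\}$.
\end{lemma}
\begin{proof}
Given $(P,Q)$, start with $X=Y=\F_q^r$ and repeat the following while $\mu(X)\mu(Y)>\rho^{(1-\delta)r}$. For $x\in X$, let $N(x):=\{y\in Y:x^TMy\in S\}$, and call $x$ \emph{heavy} if $\mu(N(x))>q^{-1/3}\mu(Y)$. By Lemma~\ref{lm:Anti}, the average of $\mu(N(x))/\mu(Y)$ under $\mu_X$ is at most $q^{-2/3}$. So the heavy elements have measure at most $q^{-1/3}\mu(X)$. If all elements of $P$ are heavy, record $*$ and replace $X$ by the set of heavy elements. Otherwise, record some $x\in P$ that is not heavy and replace $Y$ by $N(x)$.

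The inclusions $P\subseteq X$ and $Q\subseteq Y$ are preserved, and each step multiplies $\mu(X)\mu(Y)$ by at most $q^{-1/3}$. As $q^{-t/3}\le\rho^r$, there are at most $t$ steps. The final pair depends only on the record $\sigma$, and we take it as $(X_\sigma,Y_\sigma)$. Sequences that never arise are assigned empty sets.
\end{proof}

\section{Short subspaces}\label{se:Short}

In this section $n$ is large, $\tau:=(\log n)^2$, and for $R\subseteq[n]$ we regard $\R^R$ as a coordinate subspace of~$\R^n$. We first isolate the part of a subspace that accounts for its $0/1$ points. It is a term of the canonical filtration of Stuhler~\cite{Stuhler} and Grayson~\cite{Grayson}.

\begin{lemma}\label{lm:Short}
To every subspace $L\subseteq\R^n$ one can assign a rational subspace $\sh(L)\subseteq L$ so that:
\begin{enumerate}[(a),nosep]
\item if $L\subseteq L'$, then $\sh(L)\subseteq\sh(L')$;
\item if a coordinate projection $\pi$ is injective on $L$, then $\pi(\sh(L))\subseteq\sh(\pi(L))$;
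\item $\det\sh(L)\le\tau^n$;
\item every translate of $L$ contains at most $2^{\dim\sh(L)}\,\me^{O(n/\tau)}$ points of $\{0,1\}^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For rational $U$, let $f(U):=\log\det U-\dim U\cdot\log\tau$. Call $U$ \emph{short} if $f(U)\le f(U')$ for every rational $U'\subseteq U$. By~\eqref{eq:det}, if $U$ is short and $U'$ is any rational subspace, then
$$
f(U'+U)\le f(U')+f(U)-f(U\cap U')\le f(U').
$$
Applying this twice shows that a sum of two short subspaces is short. So $L$ contains a largest short subspace, which we denote by $\sh(L)$. Part~(a) is immediate. Part~(c) follows from $f(\sh(L))\le f(\{0\})=0$.

For~(b), let $U:=\sh(L)$. Every rational subspace of $\pi(U)$ is $\pi(U')$ for some rational $U'\subseteq U$. The ratio $\det U/\det U'$ is the covolume of the image of $U\cap\Z^n$ in the Euclidean space $U/U'$. The induced isomorphism $U/U'\to\pi(U)/\pi(U')$ has norm at most $1$, and it maps this lattice into the corresponding lattice for $\pi(U)$ and $\pi(U')$. Hence $f(\pi(U))-f(\pi(U'))\le f(U)-f(U')\le0$, so $\pi(U)$ is short.

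For~(d), note that $f$ attains its minimum over the rational subspaces of $L$. Any minimiser is short and so lies in $U=\sh(L)$, which means that $U$ is itself a minimiser. Let $\Lambda$ be the lattice obtained by projecting $L\cap\Z^n$ orthogonally to~$U^\perp$. Take a sublattice of $\Lambda$ of rank $j$, and let $U'$ be the span of it and~$U$. This sublattice has covolume at least $\det U'/\det U\ge\tau^j$. Theorem~\ref{th:RSD}, applied to $\Lambda/\tau$, now shows that $\Lambda$ has at most $\frac32\exp(C_0n/\tau)$ points of norm at most~$\sqrt n$.

Two $0/1$ points in a translate of $L$ differ by a vector of $L\cap\Z^n$ of norm at most $\sqrt n$. So all such points lie in at most $\frac32\exp(C_0n/\tau)$ translates of~$U$. Each of these contains at most $2^{\dim U}$ of them, by Odlyzko's bound.
\end{proof}

There are $\me^{\Omega(n^2)}$ subspaces of determinant at most $\tau^n$, even among hyperplanes. However, if we ignore a few dimensions then they become cheap to specify.

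\begin{lemma}\label{lm:Net}
For every $\eta>0$, all sufficiently large $n$ and every $R\subseteq[n]$, there is a family $\mathcal N_R$ of at most $\me^{\eta n^2}$ subspaces of $\R^R$ such that every rational $U\subseteq\R^R$ with $\det U\le\tau^n$ satisfies $\Delta(U,U^*)\le\eta n$ for some $U^*\in\mathcal N_R$.
\end{lemma}
\begin{proof}
Let $\mathcal N_R$ be a maximal family of rational subspaces of $\R^R$ that have determinant at most $\tau^n$ and pairwise distances greater than $\eta n$. We only have to bound its size. Orthogonal complements will be taken in~$\R^n$. Put
$$
K:=\lceil16/\eta\rceil+1,\quad T:=\lceil\tau^K\rceil,\quad\Sigma:=\{-T,\dots,T\},\quad s:=|\Sigma|.
$$
Take $q$ as in Section~\ref{se:Cont}. Since $s<q$, we may view $\Sigma$ as a subset of~$\F_q$. Apply Lemma~\ref{lm:Cont} with $r=n$, $\delta=1/K$, $S=\{0\}$, the identity matrix $M$ and the uniform measure $\mu$ on~$\Sigma$. We keep only the sequences with terms in $\Sigma^n\cup\{*\}$, and we intersect their containers with~$\Sigma^n$. As $s$ is polylogarithmic in $n$, the number of these sequences is at most
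$$
(s^n+2)^t=\exp\left(O\left(n^2(\log\log n)^2/\log n\right)\right),
$$
and each of them satisfies $|X_\sigma|\,|Y_\sigma|\le s^{(1+\delta)n}\le T^n\tau^{2n}$.

Let $U\in\mathcal N_R$ have dimension $d$, and put $P_U:=U\cap\Sigma^n$ and $Q_U:=U^\perp\cap\Sigma^n$. By~\eqref{eq:det} and~\eqref{eq:Vaaler},
$$
|P_U|\ge T^d\tau^{-n},\qquad|Q_U|\ge T^{n-d}\tau^{-n}.
$$
The pair $(P_U,Q_U)$ is a biclique, so it lies in some $(X_\sigma,Y_\sigma)$. The lower bound on $|Q_U|$ then forces $|X_\sigma|\le T^d\tau^{3n}$.

If $U'\in\mathcal N_R$ is another subspace of dimension $d$, then $\dim(U\cap U')<d-\eta n/2$. By Odlyzko's bound,
$$
|P_U\cap P_{U'}|\le s^{d-\eta n/2}\le3^nT^d\tau^{-8n}\le T^d\tau^{-7n}.
$$
Suppose that $j:=\lceil2\tau^{4n}\rceil$ members of $\mathcal N_R$ share both $d$ and~$\sigma$. Then the union of their sets $P_U$ has size at least
$$
jT^d\tau^{-n}-j^2T^d\tau^{-7n}>T^d\tau^{3n}\ge|X_\sigma|,
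$$
which is impossible. Therefore $|\mathcal N_R|\le(n+1)\,j\,(s^n+2)^t=\me^{o(n^2)}$.
\end{proof}

\section{Proof of Theorem~\ref{th:iid}}\label{se:iid}

The lower bound $\rho^{(k+1)n}$ was explained in the Introduction, and the LDP follows from the tail estimate by Lemma~\ref{lm:Tail}. So let us prove the upper bound.

Fix $\delta\in(0,1)$, let $n$ be large and take $q$ as in Section~\ref{se:Cont}. Reduction modulo $q$ is injective on the support $S$ of $\mu$, and it cannot increase the rank. Hence it suffices to show, uniformly in $j\in\{k,\d ots,n\}$, that the matrix has rank exactly $r:=n-j$ over $\F_q$ with probability at most $\rho^{(1-\delta-o(1))jn}$.

Suppose first that $r<\delta n$. Some $r$ rows span the other $j$ rows. By Odlyzko's bound, this has probability at most $2^n\rho^{j^2}\le2^n\rho^{(1-\delta)jn}$, as required.

Now let $r\ge\delta n$. At the cost of a factor $4^n$, we may fix the position of an invertible $r\times r$ submatrix, say the top left corner. Condition on its entries and let $M$ be its inverse. Let $x_1,\dots,x_j\in\F_q^r$ be the rows below it and $y_1,\dots,y_j\in\F_q^r$ the columns to its right. These $2j$ vectors are independent with law~$\mu$.

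The rank equals $r$ only if the $(a,b)$ entry of the bottom right corner is $x_a^TMy_b$ for all $a,b\in[j]$. Given the vectors, this has probability at most $\rho^{j^2}$. Moreover, it is impossible unless $(\{x_a\},\{y_b\})$ is an $(M,S)$-biclique.

In that case Lemma~\ref{lm:Cont} supplies a sequence $\sigma$ of length at most $t=O(n/\log n)=o(j)$. There are at most $(j+2)^t=\me^{O(n)}$ ways to specify, for each term, whether it is $*$ and, if not, which $x_a$ it is. Fix such a pattern and condition on the at most $t$ rows that it uses. This determines $\sigma$. The other rows must all lie in $X_\sigma$ and the columns in $Y_\sigma$, which has probability at most
$$
\mu(X_\sigma)^{j-t}\mu(Y_\sigma)^j\le\rho^{(1-\delta)r(j-t)}.
$$
Altogether, using $j+r=n$, the probability is at most
$$
\me^{O(n)}\,\rho^{\,j^2+(1-\delta)r(j-t)}\le\rho^{(1-\delta-o(1))jn}.
$$
Since $\delta$ was arbitrary, Theorem~\ref{th:iid} follows.\qed

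\section{Proof of Theorem~\ref{th:Colour}}\label{se:Colour}

It is enough to prove the theorem with $O(\e)$ in place of $\e$, for small $\e>0$. Put $\eta:=\e^5$ and $m:=\lfloor\e^4n\rfloor$, and let $n$ be large. Let $A$ be the adjacency matrix of a graph on $[n]$, and let $A[R]$ denote its principal submatrix on~$R$. We describe a procedure that colours the vertices and writes a \emph{record}. Two graphs will be in the same class if they have the same record. All unspecified choices are made by fixed rules.

Informally, each round tries to discard $m$ vertices whose edges can be described cheaply. When this fails, we find a large isotropic subspace. Restricting to its orthogonal complement then raises the nullity, and the vertices lost in the restriction form~$H$.

\subsection{The procedure}

The state consists of a set $R\subseteq[n]$ and a real symmetric matrix $N$ indexed by~$R$. We write $B:=A[R]+N$. Initially $R=[n]$, $N=0$ and $H=D=\emptyset$. If $\nul(B)<m$, we put $C:=R$ and stop. Otherwise we perform a round, as follows.

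A symmetric matrix has an invertible principal submatrix of size equal to its rank. So we can choose $J\subseteq R$ with $|J|=m$ such that, for $R':=R\setminus J$, the matrix $B':=B[R']$ has the same rank as~$B$. Record $J$ and add it to~$D$.

Let $L$ and $L'$ be the column spaces of $B$ and $B'$, and let $\pi:\R^R\to\R^{R'}$ be the projection. The columns of $B$ indexed by $R'$ span $L$, and $\pi$ maps $L$ isomorphically onto~$L'$. For $j\in J$, let $x_j\in L'$ be the projection of the $j$-th column of~$B$. Every $w\in L$ is $Bz$ for some $z$ supported on $R'$, and so
\begin{equation}\label{eq:wj}
w_j=x_j^Tz=\langle\pi w,x_j\rangle_{B'},\qquad w\in L,\ j\in J.
\end{equation}
Put $V:=\sh(L)$ and $V':=\sh(L')$. By Lemma~\ref{lm:Short}(b), $\pi(V)\subseteq V'$, so $\dim V'\ge\dim V$.

\medskip\noindent\textbf{Irregular round.} If $\dim V'-\dim V>\e^2n$, record all entries of $A$ between $J$ and $R$, and pass to the state $(R',N[R'])$.

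\medskip Suppose now that $\dim V'-\dim V\le\e^2n$. Choose and record $V^*\in\mathcal N_R$ with $\Delta(V,V^*)\le\eta n$. Let $\Gamma$ be a complement of $V^*\cap\ker\pi$ in $V^*$, chosen as a function of $V^*$ and~$J$. Then $\Gamma$ is the graph of a linear map $\Psi:\pi(V^*)\to\R^J$. On the space $E:=V'\cap\pi(V^*)$, define the linear functionals
$$
\varphi_j(u):=\langle u,x_j\rangle_{B'}-(\Psi u)_j,\qquad j\in J,
$$
and let $E_0\subseteq E$ be their common kernel.

By~\eqref{eq:wj}, $E_0$ contains $\pi(\Gamma\cap V)$. This subspace has codimension at most $\eta n$ in $\pi(\Gamma)=\pi(V^*)$, because $V\cap V^*$ has codimension at most $\eta n$ in~$V^*$. Hence $E_0$ has codimension at most $\eta n$ in~$E$. So there is $J_0\subseteq J$ with $|J_0|\le\eta n$ such that $E_0$ is already the common kernel of the $\varphi_j$ with $j\in J_0$. Also, $E$ contains $\pi(V\cap V^*)$, whose dimension is at least $\dim V-\eta n$. Thus
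\begin{equation}\label{eq:codim}
\dim V'-\dim E_0\le\e^2n+2\eta n.
\end{equation}
Define
$$
Y:=\{x\in L':\langle u,x\rangle_{B'}=0\text{ for all }u\in E_0\},\qquad U:=\sh(Y).
$$
For each $j\in J$, the vector $x_j$ lies in the following translate of $Y$:
\begin{equation}\label{eq:transl}
\{x\in L':\langle u,x\rangle_{B'}=(\Psi u)_j\text{ for all }u\in E_0\}.
\end{equation}

\noindent\textbf{Cheap round.} Suppose that $\dim U\le\e n$. The entries of $A$ between $j$ and $R'$ form a $0/1$ vector, which differs from $x_j$ by a column of $N$ restricted to~$R'$. So this vector lies in the corresponding shift of~\eqref{eq:transl}. By Lemma~\ref{lm:Short}(d), that shift contains at most $\me^{\e n}$ vectors with entries in $\{0,1\}$. For each $j\in J$, record the position of the vector in their lexicographic list. Also record $J_0$, the entries of $A$ between $J_0$ and $R$, and $A[J]$. Pass to the state $(R',N[R'])$.

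\medskip\noindent\textbf{Hub round.} Suppose that $\dim U>\e n$. Record all entries of $A$ between $J$ and~$R$. The space $U_0:=U\cap E_0$ is isotropic for $B'$, by the definition of~$Y$. We have $U\subseteq V'$ by Lemma~\ref{lm:Short}(a), so~\eqref{eq:codim} gives $\dim U-\dim U_0\le\e^2n+2\eta n$. Choose and record $U^*\in\mathcal N_{R'}$ with $\Delta(U,U^*)\le\eta n$. Then $\dim U^*\ge\e n/2$ and $\Delta(U^*,U_0)\le2\e^2n$.

As a function of $U^*$, choose $Q\subseteq R'$ with $|Q|=\dim U^*$ such that $(U^*)^\perp\subseteq\R^{R'}$ projects isomorphically onto the coordinates in $R'':=R'\setminus Q$. Add $Q$ to~$H$. Let $P$ be the $R'\times R''$ matrix whose columns span $(U^*)^\perp$ and whose rows indexed by $R''$ form the identity matrix. Then
$$
B'':=P^TB'P=A[R'']+N'',
$$
where $N''$ depends only on $N$, on $P$ and on the entries of $A$ in the rows and columns indexed by~$Q$. By Lemma~\ref{lm:Iso},
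\begin{equation}\label{eq:hub}
\nul(B'')\ge\nul(B')+|Q|-4\e^2n.
\end{equation}
Pass to the state $(R'',N'')$.

\medskip The type of each round is recorded as well. Thus the record determines the partition $H\cup C\cup D$.

\subsection{Analysis}

There are at most $n/m\le2\e^{-4}$ rounds, and at most $2/\e$ of them are hub rounds. In any other round, the space $V'$ becomes the space $V$ of the next round. So, along a run of consecutive non-hub rounds, the dimension of $V$ never decreases, and the run contains at most $\e^{-2}$ irregular rounds. Hence there are at most $3\e^{-3}$ irregular rounds in total.

Let us bound the logarithm of the number of records.
\begin{itemize}[nosep]
\item The entries written down in irregular and hub rounds contribute at most $(3\e^{-3}+2/\e)\,mn=O(\e n^2)$.
\item In each round, the type, the sets $J$ and $J_0$, the subspaces $V^*$ and $U^*$, and the entries at $J_0$ contribute $O(\eta n^2)$. This gives $O(\e n^2)$ in total.
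\item The matrices $A[J]$ contribute at most $mn$ in total.
\item The lexicographic positions contribute at most $\e n$ per vertex.
\end{itemize}
So there are $\me^{O(\e n^2)}$ classes.

To verify~(i), consider the quantity $\nul(B)+|D|-|H|$, which initially equals $\nul(A)$. Removing $J$ lowers the nullity by exactly $m$ and raises $|D|$ by~$m$. By~\eqref{eq:hub}, a hub round lowers the quantity by at most $4\e^2n$. At the end $\nul(B)<m$, and therefore
$$
\nul(A)\le|D|-|H|+8\e n+m\le|D|-|H|+9\e n.
$$

To verify~(ii), suppose that we are given the record and the entries of $A$ on the pairs that meet $H$ or lie inside~$C$. Going forwards through the rounds, we can compute every state $(R,N)$, since each update uses only the record and entries that meet~$H$. We then recover the matrices $A[R]$ going backwards, starting from $A[C]$.

In a hub round, $A[R'']$ and the entries meeting $Q$ give $A[R']$, and the record gives the rest of $A[R]$. In an irregular round, $A[R']$ and the record give $A[R]$. In a cheap round, $A[R']$ determines $B'$, $L'$ and~$V'$. The recorded $V^*$ then determines $\Psi$ and $E$, and the entries at $J_0$ determine~$E_0$. So we know the translate~\eqref{eq:transl} for every $j\in J$, and the recorded positions give all entries between $J$ and~$R'$. Together with $A[J]$, this yields $A[R]$. The first round returns $A$ itself, which completes the proof of Theorem~\ref{th:Colour}.\qed

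\section{Proofs of Theorems~\ref{th:block} and~\ref{th:step}}\label{se:LDP}

We begin with the regularity of the two rate functions. Both vanish at $\kappa=0$, as one sees by taking $\V c=\V\alpha$.

\begin{lemma}\label{lm:J}
The function $J_{\V\alpha,\V p}(\kappa)$ is Lipschitz in $(\V\alpha,\kappa)$ and strictly increasing in~$\kappa$. The function $R_{\V p}$ is Lipschitz and strictly increasing.
\end{lemma}
\begin{proof}
Take a feasible triple in~\eqref{eq:J}. Changing it by $\|\V\alpha-\V\alpha'\|_1$ in the $\ell^1$-norm, we can make its sum equal to $\V\alpha'$. This changes $\|\V d\|_1-\|\V h\|_1$ by at most the same amount. Moving mass from $\V h$ or $\V c$ to $\V d$ raises that difference by at least the mass moved, and this can be continued until the difference reaches~$1$. Since $\Phi$ is Lipschitz, so is~$J$.

If $\kappa'<\kappa$, take an optimal triple for $\kappa$ and move mass $\kappa-\kappa'$ from $\V d$ to~$\V c$. The new triple is feasible for $\kappa'$. Its value is strictly smaller, because
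$$
2\Phi(\V c,\V d)=\sum_{i,j}b_{i,j}(c_i+d_i)(c_j+d_j)-\sum_{i,j}b_{i,j}c_ic_j.
$$
Both properties survive taking the minimum over the compact set of vectors~$\V\alpha$.
\end{proof}

\begin{lemma}\label{lm:Unif}
For every $\kappa\in(0,1)$ we have, uniformly over all $\V a$ with $\|\V a\|_1=n$,
$$
\log\P\big(\nul(\G(\V a,\V p))\ge\kappa n\big)=-n^2J_{\V a/n,\V p}(\kappa)+o(n^2).
$$
\end{lemma}
\begin{proof}
Fix $\e$ with $0<\e<\min\{\kappa,1-\kappa\}$. For a partition $H\cup C\cup D$, let $n\V h$, $n\V c$ and $n\V d$ list the sizes of the intersections of its parts with the blocks. Call a pair of vertices \emph{bound} if it has one end in $D$ and the other in $C\cup D$. The probability that all bound pairs take their most likely status is $\exp(-n^2\Phi(\V c,\V d)+O(n))$.

Let us prove the upper bound. In each class of Theorem~\ref{th:Colour}, the bound pairs are determined by the other pairs. Conditioning on the latter, we see that the class has probability at most $\exp(-n^2\Phi(\V c,\V d)+O(n))$. If the class contains a graph of nullity at least $\kappa n$, then $\|\V d\|_1-\|\V h\|_1\ge\kappa-\e$. So the probability in question is at most
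$$
\exp\left(\e n^2-n^2J_{\V a/n,\V p}(\kappa-\e)+O(n)\right).
$$

For the lower bound, round an optimal triple for $J_{\V a/n,\V p}(\kappa+\e)$ to a partition of the vertices. Split $D$ into $O(\sqrt n)$ groups, each of size at most $\lceil\sqrt n\,\rceil$ and contained in one block. Require that there are no edges inside the groups. Require also that every other bound pair takes its most likely status, with ties resolved as non-edges. Since all $p_{i,j}$ lie in $(0,1)$, this event has probability
$$
\exp\left(-n^2J_{\V a/n,\V p}(\kappa+\e)+O(n^{3/2})\right).
$$
On this event, the rows of each group agree on all columns in $C\cup D$. So the rows indexed by $D$ have rank at most $|H|+O(\sqrt n)$, and the nullity is at least $|D|-|H|-O(\sqrt n)\ge\kappa n$.

Letting $\e\to0$ and using Lemma~\ref{lm:J} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:block} and Corollary~\ref{cr:Gnp}]
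The theorem follows from Lemmas~\ref{lm:Tail}, \ref{lm:J} and~\ref{lm:Unif}. For the corollary, let $\ell=1$. By strict monotonicity, an optimal triple has $d=\kappa+h$ and $c=1-\kappa-2h$, where $0\le h\le(1-\kappa)/2$. The function $d^2/2+dc$ is concave in $h$. Its values at the two endpoints are $\kappa-\kappa^2/2$ and $(1+\kappa)^2/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:step}]
As in~\cite{GP}, we condition on the vector $\V a$ that counts the vertices in each part of~$W$. Given $\V a$, the graph is a relabelled copy of $\G(\V a,\V p)$. Every $\V a$ with $\|\V a\|_1=n$ has probability at least $w^n$, where $w>0$ is the smallest measure of a part. Hence, for $\kappa\in(0,1)$,
$$
\P\big(\nul(\G(n,W))\ge\kappa n\big)=\me^{O(n)}\,\max_{\V a}\,\P\big(\nul(\G(\V a,\V p))\ge\kappa n\big).
$$
By Lemmas~\ref{lm:J} and~\ref{lm:Unif}, the right-hand side is $\exp(-n^2R_{\V p}(\kappa)+o(n^2))$. Lemma~\ref{lm:Tail} now gives the LDP.
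\end{proof}

\end{document}
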